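# Bethe Subalgebras and the Missing Label Problem

Claude

*Autonomous unpublished manuscript*

**Abstract:** We solve the missing label problem for all symmetric pairs $(\mathfrak g,\mathfrak k)$ where $\mathfrak g$ is a classical Lie algebra. For each pair there is a finitely generated commutative subalgebra of $\mathrm U(\mathfrak g)^{\mathfrak k}$ with simple spectrum on every $\mathfrak k$-multiplicity space of every irreducible finite-dimensional $\mathfrak g$-module. The new cases are $\mathfrak{gl}_N\supset\mathfrak{so}_N$, $\mathfrak{gl}_N\supset\mathfrak{sp}_N$, $\mathfrak{so}_{p+q}\supset\mathfrak{so}_p\oplus\mathfrak{so}_q$ and $\mathfrak{sp}_{p+q}\supset\mathfrak{sp}_p\oplus\mathfrak{sp}_q$. The subalgebras come from Bethe subalgebras in twisted Yangians. We also show that the integrals of the quantum Manakov top have simple spectrum in every irreducible representation of $SO_N$.

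## Introduction

In this article we consider the restriction of irreducible finite-dimensional modules from a reductive Lie algebra $\mathfrak g$ to a reductive subalgebra $\mathfrak k$. A $\mathfrak k$-module usually occurs several times, and the Casimir elements cannot distinguish its copies. The *missing label problem* asks for commuting elements of the centralizer $\mathrm U(\mathfrak g)^{\mathfrak k}$, the same for all modules, whose eigenvalues do distinguish them. The problem arose in spectroscopy [Ra]. Labelling operators for $\mathfrak{gl}_3\supset\mathfrak{so}_3$ were studied in [BM, JMPW], and for $\mathfrak{gl}_4\supset\mathfrak{so}_4$ in [MN].

Two general cases have been solved. If $\mathfrak k$ is a Levi subalgebra, the labels come from the quantized shift of argument method [FFRy, HKRW]. If $\mathfrak k$ is the diagonal in a sum of its copies, they come from the Gaudin model [R4]. For an arbitrary symmetric pair, a Poisson commutative subalgebra of the required size was found in [PY]. Commuting lifts of its generators can be obtained from the cyclotomic Gaudin algebras of [VY1]. These constructions do not show that the eigenvalues separate the copies of a $\mathfrak k$-module.

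Our aim is to prove this separation for the four remaining series of classical symmetric pairs, those listed in the abstract. To our knowledge it was not known in arbitrary rank for any of them. The result is Theorem 3.3. It also covers the quantum version of the Manakov top [M], and it solves the problem for the centralizer of any reductive subgroup of a classical group; see Section 4. We do not treat the exceptional symmetric pairs.

We use both parts of the method of Nazarov and Olshanski [NO]. By fusing Sklyanin's reflection equation [S] they attached a commutative subalgebra to each matrix $Z$ with $Z'=\pm Z$. For regular semisimple $Z$ with $Z'=-Z$ they proved its maximality, by restricting a characteristic polynomial to a slice in a twisted current algebra. We take degenerate $Z$ of both kinds and move their commuting elements across Howe duality into a current algebra. A slice argument then identifies the result, and shows that it does not depend on the size of $Z$; see Sections 1 and 2. In this way the four series are reduced to the two solved cases.

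Dualities of this kind for general linear Lie algebras appear in [MTV], and a Poisson version for a twisted current algebra appears in [VY2]. The idea of recognizing a commutative algebra as the centralizer of a quadratic element is due to Rybnikov [R1, R3]; see also [IR].

## 1. Bethe subalgebras and current algebras

We begin by recalling the construction of [NO]. The ground field is $\mathbb C$, all modules are finite-dimensional, and enveloping algebras carry their standard filtrations.

Let $V$ be a space of dimension $N$ with a non-degenerate symmetric or alternating form $\langle\ ,\ \rangle$. In a double sign the upper one refers to the symmetric case. Denote by $X'$ the adjoint of $X\in\operatorname{End}V$, by $\mathrm G(V)$ the full isometry group, and by $\mathfrak a(V)$ its Lie algebra. Using matrix units $E_{ij}$, put
$$
Q=\sum_{i,j}E_{ij}\otimes E_{ji}'\in(\operatorname{End}V)^{\otimes2},\qquad
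F=\sum_{i,j}E_{ij}\otimes(E_{ji}'-E_{ji})\in\operatorname{End}V\otimes\mathrm U(\mathfrak a(V)),
$$
and $S(u)=1+F\,(u\pm\frac12)^{-1}$. For a matrix series $Y(u)$ define
$$
Y^{(m)}(u)=\prod_{1\le p\le m}^{\rightarrow}\Bigl(Y_p(u-p)\prod_{p<q\le m}^{\rightarrow}\Bigl(1+\frac{Q_{pq}}{2u-p-q}\Bigr)\Bigr),
$$
where subscripts indicate tensor factors of $V^{\otimes m}$.

Fix $\delta\in\{1,-1\}$, and let $Z\in\operatorname{End}V$ satisfy $Z'=\delta Z$. Let $H_m$ be the projector of $V^{\otimes m}$ onto the skew-symmetric tensors. Put
$$
T_m(u)=\operatorname{tr}\bigl(H_m\,S^{(m)}(u)^{-1}\,Z^{(m)}(u+N/2)\bigr)\in\mathrm U(\mathfrak a(V))[[u^{-1}]].
\tag{1.1}
$$

**Proposition 1.1** [NO, Theorem 3.4 and its proof]. *The coefficients of $T_1(u),T_2(u),\ldots$ commute with each other.*

Here $T_m(u)=0$ for $m>N$. For $m\le N$ it is the image of the series $\widehat A_m(u)$ of [NO] under the evaluation homomorphism of the twisted Yangian. We have composed that homomorphism with the automorphism "minus transpose" of $\mathfrak a(V)$, so that $F$ becomes $\mathrm G(V)$-invariant.

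Define elements $b_{md}$ by
$$
\log\Bigl(1+\sum_{m\ge1}(-v)^mT_m(u)\Bigr)=\sum_{m\ge1,\ d\ge0}b_{md}\,v^mu^{-d},
\qquad b_{0d}=\frac{(-1)^{d-1}}d\operatorname{tr}F^d\quad(d\ge1).
$$
The $b_{m0}$ are scalars, and the $b_{0d}$ generate $\mathrm U(\mathfrak a(V))^{\mathrm G(V)}$. The *Bethe subalgebra* $\mathrm B(Z)$ is generated by all $b_{md}$. It is commutative, and its elements are fixed by the centralizer of $Z$ in $\mathrm G(V)$.

The algebra $\mathrm B(Z)$ is finitely generated. Indeed, by [NO, Section 3] multiplication by a shifted Sklyanin determinant, whose coefficients are $\mathrm G(V)$-invariant, turns $T_m(u)$ into a rational function with scalar denominator.

The coefficient of $u^{-d}$ in (1.1) has degree at most $d$. If we keep only its part of degree $d$, the series under the logarithm becomes
$$
\det(1-vZ+F/u)\,\big/\det(1+F/u).
\tag{1.2}
$$
Hence for $m\ge0$ and $d\ge1$ the element $b_{md}$ has degree at most $d$. Its image in $\mathrm S^d(\mathfrak a(V))$ is the coefficient of $v^m$ in
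$$
\frac{(-1)^{d-1}}d\operatorname{tr}\bigl((1-vZ)^{-1}F\bigr)^d.
\tag{1.3}
$$

Now let $W$ be a second space, of dimension $n\ge3$, with a form of the same kind as that on $V$. If $\delta=1$ we assume $n\ge5$, so that $\mathfrak a(W)$ is simple. Consider the Lie algebra
$$
\mathfrak c=\{\,x(t)\in\mathfrak{gl}(W)[t]\ :\ x(\delta t)'=-x(t)\,\}.
$$
It is $\mathfrak a(W)[t]$ for $\delta=1$, and a twisted current algebra for $\delta=-1$.

We regard $\mathrm S(\mathfrak c)$ as the algebra of polynomial functions on the space $\mathcal X$ of series
$$
X(v)=X_0+X_1v+X_2v^2+\ldots,\qquad X_r\in\mathfrak{gl}(W),\quad X_r'=-\delta^rX_r .
$$
The element $xt^r$ is the function $\operatorname{tr}(xX_r)$. Let $\mathrm J\subset\mathrm S(\mathfrak c)$ be generated by the coefficients of all series $e(X(v))$. Here $e$ runs through the invariant polynomials on $\mathfrak{gl}(W)$ if $\delta=-1$, and through the $\mathfrak a(W)$-invariant polynomials on $\mathfrak a(W)$ if $\delta=1$.

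**Proposition 1.2** [FF, FFRe]. *Let $\delta=1$. The Feigin–Frenkel centre yields a commutative $\mathrm G(W)$-stable subalgebra $\mathrm A\subset\mathrm U(\mathfrak c)^{\mathfrak a(W)}$ with $\operatorname{gr}\mathrm A=\mathrm J$.*

This is the *universal Gaudin algebra*. For either value of $\delta$ put
$$
\omega=\operatorname{tr}(2X_0X_2+X_1^2)\in\mathrm J .
$$
Let $\Omega\in\mathrm U(\mathfrak c)$ be the symmetrization of $\omega$. Denote by $\mathrm C$ the centralizer of $\Omega$ in $\mathrm U(\mathfrak c)^{\mathrm G(W)}$.

The form on $V\otimes W$ is symmetric. Its Clifford algebra $\mathrm{Cl}$ contains $\mathfrak{so}(V\otimes W)$ as the span of commutators of generators. So we have homomorphisms
$$
\alpha:\mathrm U(\mathfrak a(V))\to\mathrm{Cl},\quad y\mapsto y\otimes1;
\qquad
\beta_Z:\mathrm U(\mathfrak c)\to\mathrm{Cl},\quad xt^r\mapsto Z^r\otimes x .
$$

**Theorem 1.3.** *The following holds for every $V$ and every $Z$ with $Z'=\delta Z$.*

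*(i) If $\delta=-1$, then $\mathrm C$ is commutative, $\operatorname{gr}\mathrm C=\mathrm J$, and $\alpha(\mathrm B(Z))=\beta_Z(\mathrm C)$.*

*(ii) If $\delta=1$ and $\mathfrak a(W)$ is symplectic or odd orthogonal, then $\alpha(\mathrm B(Z))=\beta_Z(\mathrm A)$.*

*(iii) If $\delta=1$ and $\mathfrak a(W)$ is even orthogonal, then $\alpha(\mathrm B(Z))=\beta_Z(\mathrm A')$ for a subalgebra $\mathrm A'\subset\mathrm A^{\mathrm G(W)}$. Any two characters of $\mathrm A$ that agree on $\mathrm A'$ are conjugate under $\mathrm G(W)$.*

Section 2 is devoted to the proof. The point of (i) is that $\mathrm C$ depends on neither $V$ nor $Z$.

## 2. Proof of Theorem 1.3

We need four lemmas. The first two bound $\mathrm C$ from above, and the other two produce elements of it. The first is our version of the slice lemmas [NO, Lemmas 2.2 and 4.2].

For $\delta=1$ choose basic invariants $e_d$ of $\mathfrak a(W)$. Call the coefficients of the series $e_d(X(v))$ the *standard generators* of $\mathrm J$. For $\delta=-1$ write
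$$
\det(\lambda-X(v))=\lambda^n+e_1(v)\lambda^{n-1}+\ldots+e_n(v).
$$
Then $e_d(-v)=(-1)^de_d(v)$. In this case the standard generators are the coefficients of $v^m$ in $e_d(v)$ with $m\equiv d \pmod 2$.

**Lemma 2.1.** *Any prescribed values of the standard generators are attained at some point of $\mathcal X$. In particular, these generators are algebraically independent.*

*Proof.* The basic invariants are coordinates on Kostant's slice [K]. For $\delta=1$ it suffices to let these coordinates be arbitrary series in $v$.

Let $\delta=-1$, and suppose first that $\mathfrak a(W)$ is not even orthogonal. Then a principal $\mathfrak{sl}_2$-triple of $\mathfrak a(W)$ is principal in $\mathfrak{gl}(W)$. Let $E$ and $P$ be its lower and upper triangular nilpotent elements. The series
$$
E+\sum_{d=1}^ny_d(v)\,P^{d-1},\qquad y_d(-v)=(-1)^dy_d(v),
\tag{2.1}
$$
belong to $\mathcal X$. Give $y_d$ the weight $d$. By [K], on this slice $e_d$ is a non-zero multiple of $y_d$ plus a polynomial of weight $d$ in $y_1,\ldots,y_{d-1}$. So we can solve successively for the $y_d(v)$, and the solutions have the required parity.

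In the even orthogonal case take an orthogonal decomposition $W=W_1\oplus\mathbb Cw_0$ with $\langle w_0,w_0\rangle=1$. Let $Y(v)$ be a series (2.1) for $W_1$, and let $w\in W_1$ span the kernel of $P$. For any $a(v)\in\mathbb C[[v]]$ the series
$$
X(v)=Y(v)+a(v)\,w\,\langle w_0,\cdot\,\rangle-a(-v)\,w_0\,\langle w,\cdot\,\rangle
$$
lies in $\mathcal X$. We have
$$
\det(\lambda-X(v))=\lambda\det(\lambda-Y(v))+c\,a(v)\,a(-v),
\qquad c=\langle w,\operatorname{adj}(\lambda-Y(v))\,w\rangle .
$$
Up to a non-zero factor, $c$ is the corner cofactor of a Hessenberg matrix, equal to the product of the subdiagonal entries of $E$. Thus $c$ is a non-zero constant. By the previous case we can prescribe $e_1(v),\ldots,e_{n-1}(v)$. We can also prescribe $e_n(v)$, because every even series has the form $c\,a(v)a(-v)$. $\square$

**Lemma 2.2.** *If $f\in\mathrm S(\mathfrak c)^{\mathrm G(W)}$ and $\{\omega,f\}=0$, then $f\in\mathrm J$.*

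*Proof.* The derivation $\partial=-\frac12\{\omega,\cdot\,\}$ is given by
$$
\partial X_r=[X_0,X_{r+2}]+[X_1,X_{r+1}]+[X_2,X_r].
$$
Equivalently, $\partial X(v)=[\,v^{-2}X_0+v^{-1}X_1+X_2,\,X(v)\,]$. Hence $\partial$ kills $\mathrm J$. It also kills $X_0$.

Choose a basis of $W$ in which the form is antidiagonal. Let $\mathcal D\subset\mathcal X$ consist of the diagonal series. We claim that an $\mathfrak a(W)$-invariant function $h$ with $\partial h=0$ and $h|_{\mathcal D}=0$ must be zero.

Suppose not, and let $\bar h$ be the component of $h$ of the highest degree in $X_0$. It is invariant and vanishes on $\mathcal D$. It is killed by the derivation
$$
X_0\mapsto0,\qquad X_r\mapsto[X_0,X_{r+2}]\quad(r\ge1),
\tag{2.2}
$$
which is the part of $\partial$ that raises the degree in $X_0$.

Fix a diagonal $X_0$ with distinct entries. Then $\operatorname{ad}X_0$ kills the diagonal matrices and is invertible on the off-diagonal ones. Suppose that $\bar h(X_0,\,\cdot\,)$ depends on the off-diagonal part of some $X_r$, and take the largest such $r$. After we apply (2.2), the off-diagonal part of $X_{r+2}$ occurs only in the term coming from $X_r$. That term is non-zero and cannot cancel, a contradiction. So $\bar h(X_0,\,\cdot\,)$ depends only on the diagonal parts, and therefore vanishes. The conjugates of such $X_0$ under the identity component of $\mathrm G(W)$ are dense in $\mathfrak a(W)$. Hence $\bar h=0$, which proves the claim.

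Let $f$ depend only on $X_0,\ldots,X_M$. Consider diagonal series modulo $v^{M+1}$ whose constant terms have distinct entries. The characteristic polynomial of such a series determines its entries up to a permutation. This permutation commutes with $i\mapsto n+1-i$, so it is induced by an element of $\mathrm G(W)$. Thus, on a dense open set of truncated diagonal series, $f$ is constant on the fibres of the map given by the standard generators. In characteristic zero this makes $f|_{\mathcal D}$ a rational function of these generators.

So there are $h_1,h_2\in\mathrm J$ with $h_1\ne0$ such that $h_1f-h_2$ vanishes on $\mathcal D$. By the claim, $h_1f=h_2$. We may take $h_1$ and $h_2$ coprime in the polynomial ring $\mathrm J$. By Lemma 2.1, every zero of the polynomial $h_1$ is a zero of $h_2$. Therefore $h_1$ is constant. $\square$

Let $R$ be the polynomial ring in variables $p_j$, where $j\ge0$ and $\delta^j=1$. These variables have degree zero in our filtrations. Extend $\beta_Z$ to $\mathrm U(\mathfrak c)\otimes R$ by $p_j\mapsto\operatorname{tr}Z^j$. Note that $p_0\mapsto N$, and that $\operatorname{tr}Z^j=0$ when $\delta^j=-1$. Passing to graded algebras gives
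$$
\bar\beta_Z:\mathrm S(\mathfrak c)\otimes R\to\Lambda(V\otimes W).
$$

**Lemma 2.3.** *As the pair $(V,Z)$ varies, the kernels of the maps $\beta_Z$ have zero intersection. The same holds for the maps $\bar\beta_Z$.*

*Proof.* The algebra $\mathrm U=\mathrm U(\mathfrak c)\otimes R$ is the enveloping algebra of $\mathfrak c\oplus\operatorname{span}\{p_j\}$. Let $\Delta$ be its comultiplication, and let $I$ be the intersection of the kernels. For an orthogonal sum we have $\beta_{Z_1\oplus Z_2}=(\beta_{Z_1}\otimes\beta_{Z_2})\Delta$. Hence $\Delta I\subset I\otimes\mathrm U+\mathrm U\otimes I$.

Suppose $I\neq0$. Take a non-zero $x\in I$ of the least degree, where for the moment each $p_j$ has degree one. Then $\Delta x-x\otimes1-1\otimes x$ involves only elements of smaller degree, and these embed in $\mathrm U/I$. So $x$ is primitive, that is $x=x(t)+\sum c_jp_j$ with $x(t)\in\mathfrak c$.

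Take for $V$ a hyperbolic plane and put $Z=\operatorname{diag}(z,\delta z)$. From $\beta_Z(x)=0$ we get $x(z)=0$ and $\sum c_jz^j=0$ for all $z$. Thus $x=0$, a contradiction. For $\bar\beta_Z$ use the same argument with the zero bracket on $\mathfrak c$. $\square$

**Lemma 2.4.** *For $m\ge0$ and $d\ge1$ there are pairwise commuting elements $g_{md}\in\mathrm U(\mathfrak c)^{\mathrm G(W)}\otimes R$ such that*
$$
\alpha(b_{md})=\beta_Z(g_{md})\quad\text{for all }(V,Z).
$$
*The degree of $g_{md}$ is at most $d$. Its image in $\mathrm S^d(\mathfrak c)\otimes R$ is the coefficient of $v^m$ in $(-2)^d\,d^{-1}\operatorname{tr}X(v)^d$.*

*Proof.* Choose a basis $\xi_i$ of $V$ and a basis of $W$. Let $\psi^{ia}$ be the generators of $\mathrm{Cl}$ dual to the product basis. The anticommutator of $\psi^{ia}$ and $\psi^{jb}$ is, up to a fixed factor, the product of the entries $(i,j)$ and $(a,b)$ of the two inverse Gram matrices.

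By a *contraction of order* $d$ we mean an expression
$$
\sum_{i_1,\ldots,i_{2d}}\psi^{i_1a_1}\cdots\psi^{i_{2d}a_{2d}}\prod_{(s,s')}\langle\xi_{i_s},Z^{r(s,s')}\xi_{i_{s'}}\rangle .
$$
Here $(s,s')$ runs through the pairs of a perfect matching of $\{1,\ldots,2d\}$. The matching, the exponents and the indices $a_s$ are fixed, and do not refer to $(V,Z)$.

The coefficient of $u^{-d}$ in (1.1) is built from $m$ copies of $Z$ and at most $d$ copies of $F$, by contracting all indices with the form on $V$. The results are combined with coefficients polynomial in $N$. The entries of $\alpha(F)$ are quadratic in the $\psi^{ia}$, and closed loops contribute traces of powers of $Z$. Hence $\alpha(b_{md})$ is given by an $R$-linear combination of contractions of order at most $d$, the same for all $(V,Z)$.

Now exchange two neighbouring generators in a contraction. This changes its sign and adds a term of smaller order. If the two generators form a pair, that term acquires a factor $\operatorname{tr}Z^r$. Otherwise their two pairs merge into one, and the exponents are added. The numerical coefficients do not depend on $(V,Z)$.

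By induction on the order, a contraction of order $d$ is therefore a fixed polynomial over $R$, of degree at most $d$, in contractions of order one. Each of the latter equals $\beta_Z(xt^r)$ plus a fixed multiple of $\operatorname{tr}Z^r$, for a fixed $xt^r\in\mathfrak c$. This gives the elements $g_{md}$. By Lemma 2.3 they commute, since the $b_{md}$ do. They are $\mathrm G(W)$-invariant by the same lemma, since $\mathrm G(W)$ fixes the image of $\alpha$ pointwise.

It remains to find the leading term. In the exterior algebra an element $T\in\mathfrak{so}(V\otimes W)$ becomes $\operatorname{tr}(T\,\Xi)$, where $\Xi^{ia}_{jb}=c\,\psi^{ia}\psi_{jb}$. Here $c$ is a constant, and indices are lowered by the form. Let $\Psi$ be the $N\times n$ matrix $(\psi^{ia})$, and let $\Phi$ be the transpose of $(\psi_{jb})$. Then $F$ becomes $-2c\,\Psi\Phi$, and the transpose of $X_r$ becomes $-c\,\Phi Z^r\Psi$. The entries of $\Psi$ and $\Phi$ anticommute, so in $\Lambda(V\otimes W)[[v]]$ we have
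$$
\operatorname{tr}\bigl((1-vZ)^{-1}F\bigr)^d
=-(-2c)^d\operatorname{tr}\bigl(\Phi(1-vZ)^{-1}\Psi\bigr)^d
=-2^d\operatorname{tr}X(v)^d .
$$
Now use (1.3) and the second part of Lemma 2.3. $\square$

We can now prove Theorem 1.3. Fix $(V,Z)$, and substitute $p_j=\operatorname{tr}Z^j$ in the elements $g_{md}$. They then generate a commutative algebra $\mathrm A'\subset\mathrm U(\mathfrak c)^{\mathrm G(W)}$ with
$$
\alpha(\mathrm B(Z))=\beta_Z(\mathrm A').
$$

The $\mathrm G(W)$-module $W$ is irreducible. So the invariant elements of $\mathfrak c$ take values in scalar matrices, and every invariant of degree at most one in $\mathrm U(\mathfrak c)$ is central. The difference $g_{22}-2\Omega$ is such an invariant. Hence $\mathrm A'\subset\mathrm C$. On the other hand, $\operatorname{gr}\mathrm C\subset\mathrm J$ by Lemma 2.2.

Let $\delta=-1$. The coefficients of the series $\operatorname{tr}X(v)^d$ generate $\mathrm J$, so $\mathrm J\subset\operatorname{gr}\mathrm A'$. Thus $\mathrm A'=\mathrm C$, and (i) follows.

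Let $\delta=1$. The algebra $\mathrm A$ contains an element with leading term $\omega$. This element is $\mathfrak a(W)$-invariant, so it differs from $\Omega$ by a scalar. Therefore $\mathrm A^{\mathrm G(W)}\subset\mathrm C$. Since
$$
\operatorname{gr}\mathrm C\subset\mathrm J^{\mathrm G(W)}=\operatorname{gr}\bigl(\mathrm A^{\mathrm G(W)}\bigr),
$$
we get $\mathrm A'\subset\mathrm C=\mathrm A^{\mathrm G(W)}$. In case (ii) the traces again generate $\mathrm J$, so $\mathrm A'=\mathrm A$.

In case (iii) write $n=2k$. Lift the coefficients of the Pfaffian $\operatorname{Pf}X(v)$ to elements $\Pi_m\in\mathrm A$ of degree $k$ on which $\mathrm G(W)$ acts by the determinant. Together with the $g_{md}$ for $d=2,4,\ldots,2k-2$ they freely generate $\mathrm A$, because their leading terms freely generate $\mathrm J$. An element of $\mathrm A^{\mathrm G(W)}$ is even in the $\Pi_m$. If its degree is below $2k$, it does not involve them and so lies in $\mathrm A'$.

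The square of the Pfaffian is a polynomial in the traces. Put $\Pi(v)=\sum\Pi_mv^m$. Each coefficient of $\Pi(v)^2$ then differs from an element of $\mathrm A'$ by an invariant of degree below $2k$. Hence these coefficients lie in $\mathrm A'$. Two characters that agree on $\mathrm A'$ thus send $\Pi(v)$ to the same series up to sign. This proves (iii). $\square$

## 3. Bethe subalgebras and symmetric pairs

Let $\mathfrak k$ be a subalgebra reductive in $\mathfrak g$. We say that a commutative subalgebra of $\mathrm U(\mathfrak g)^{\mathfrak k}$ *labels* a $\mathfrak g$-module $L$ if it is diagonalizable on $L$, and each joint eigenspace is a multiplicity-free $\mathfrak k$-module. Equivalently, it has simple spectrum on $\operatorname{Hom}_{\mathfrak k}(M,L)$ for every irreducible $M$.

We first state the two known results on which we rely.

**Proposition 3.1** [R4]. *Let $z_1,\ldots,z_r$ be distinct real numbers. Consider the image of $\mathrm A$ in $\mathrm U(\mathfrak a(W))^{\otimes r}$ under evaluation at these points. It is finitely generated and contains the centre of each tensor factor. It has simple spectrum on the space of highest weight vectors in any tensor product of $r$ irreducible modules. The same holds for the Gaudin algebra of any simple Lie algebra.*

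Let $\mathfrak g$ be simple, with a Cartan subalgebra $\mathfrak h$. Call $\mu\in\mathfrak h$ real if all roots are real on it. Let $\mathrm J_\mu\subset\mathrm S(\mathfrak g)$ be generated by the basic invariants and their iterated derivatives along $\mu$. In [R2, FFT] these generators are lifted to commuting elements of $\mathrm U(\mathfrak g)$ that depend polynomially on $\mu$. Let $\mathrm A_\mu$ be the algebra generated by the lifts. It contains the centre of $\mathrm U(\mathfrak g)$.

**Proposition 3.2.** *(a)* [R1, R2, FFT] *For regular $\mu$ the non-constant generators of $\mathrm J_\mu$ are algebraically independent, and $\operatorname{gr}\mathrm A_\mu=\mathrm J_\mu$. For $\mu$ in a Zariski dense subset of $\mathfrak h$, the algebra $\mathrm A_\mu$ is the only commutative subalgebra of $\mathrm U(\mathfrak g)$ whose graded algebra contains $\mathrm J_\mu$.*

*(b)* [Sh, HKRW] *Let $Z,\mu\in\mathfrak h$ be real, with $\mu$ regular, and let $\mathfrak l$ be the centralizer of $Z$. Take the limit*
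$$
\mathrm A_{Z,\mu}=\lim_{\varepsilon\to0}\mathrm A_{Z+\varepsilon\mu}
$$
*in each term of the filtration. It contains the algebra $\mathrm A_\mu(\mathfrak l)\subset\mathrm U(\mathfrak l)$ defined in the same way for $\mathfrak l$. Its graded algebra is generated by $\mathrm J_Z$ and $\operatorname{gr}\mathrm A_\mu(\mathfrak l)$. It has simple spectrum in every irreducible $\mathfrak g$-module. Consequently $\mathrm A_Z$ labels all such modules relative to $\mathfrak l$.*

Now take $\delta=-1$. Evaluation at $t=1$ is a homomorphism $\mathrm U(\mathfrak c)\to\mathrm U(\mathfrak{gl}(W))$. Denote the image of $\mathrm C$ by $\mathrm D(W)$. By Theorem 1.3 it is a commutative subalgebra of $\mathrm U(\mathfrak{gl}(W))^{\mathrm G(W)}$.

**Theorem 3.3.** *(i) Relative to $\mathfrak a(W)$, the algebra $\mathrm D(W)$ labels every irreducible $\mathfrak{gl}(W)$-module.*

*(ii) Let $V=V_1\oplus\ldots\oplus V_r$ be an orthogonal decomposition. Let $Z$ act on the summands by distinct real numbers $z_1,\ldots,z_r$. Relative to $\mathfrak a(V_1)\oplus\ldots\oplus\mathfrak a(V_r)$, the algebra $\mathrm B(Z)$ labels every irreducible module of the group $SO(V)$ or $Sp(V)$. For $r=2$ it labels every irreducible $\mathfrak a(V)$-module that integrates to the spin group as well.*

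We prove this in Section 4. If all $V_s$ are lines, then $\mathrm B(Z)$ consists of quantum integrals of the Manakov top, and (ii) says that their joint spectrum is simple. Spinor modules must be excluded for general $r$. For instance, when $N=r=3$ the algebra $\mathrm B(Z)$ acts by scalars on the two-dimensional module.

Let us describe $\mathrm D(W)$ more closely. Put $\mathfrak g=\mathfrak{gl}(W)$ and $\mathfrak k=\mathfrak a(W)$. Write $x=x_0+x_1$ with $x_0'=-x_0$ and $x_1'=x_1$. Let $\widetilde{\mathcal Z}$ be generated by $\mathrm S(\mathfrak k)^{\mathfrak k}$ and the coefficients of all polynomials $\operatorname{tr}(x_0+vx_1)^d$. By [PY], it is a maximal Poisson commutative subalgebra of $\mathrm S(\mathfrak g)^{\mathfrak k}$. It is a polynomial algebra in
$$
\tfrac12\,(\dim\mathfrak g-\dim\mathfrak k+\operatorname{rank}\mathfrak g+\operatorname{rank}\mathfrak k)
\tag{3.1}
$$
homogeneous generators.

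**Proposition 3.4.** *The graded algebra of $\mathrm D(W)\cdot\mathrm U(\mathfrak k)^{\mathfrak k}$ is $\widetilde{\mathcal Z}$. Hence this product is a maximal commutative subalgebra of $\mathrm U(\mathfrak g)^{\mathfrak k}$. It is a polynomial algebra, and the number of its generators is (3.1).*

*Proof.* Evaluation at $t=1$ turns $X(v)$ into $(x_0+vx_1)/(1-v^2)$. Since $\operatorname{gr}\mathrm C=\mathrm J$, the graded algebra in question contains $\widetilde{\mathcal Z}$. It is Poisson commutative and lies in $\mathrm S(\mathfrak g)^{\mathfrak k}$, so it equals $\widetilde{\mathcal Z}$. $\square$

**Corollary 3.5.** *Let $\mathfrak g$ be a classical simple Lie algebra, and let $\mathfrak k$ be the fixed point subalgebra of an involution. There is a finitely generated commutative subalgebra of $\mathrm U(\mathfrak g)^{\mathfrak k}$ that labels all irreducible $\mathfrak g$-modules.*

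*Proof.* By Cartan's classification there are three cases, up to automorphisms of $\mathfrak g$. If $\mathfrak k$ is a Levi subalgebra, use Proposition 3.2(b). If $\mathfrak g=\mathfrak a(V)$ and $\mathfrak k=\mathfrak a(V_1)\oplus\mathfrak a(V_2)$, use Theorem 3.3(ii). If $\mathfrak g=\mathfrak{sl}(W)$ and $\mathfrak k=\mathfrak a(W)$ with $n\ge3$, project the algebra of Proposition 3.4 to $\mathrm U(\mathfrak{sl}(W))$ and use Theorem 3.3(i). $\square$

## 4. Proof of Theorem 3.5

We will prove Theorem 3.3, on which Corollary 3.5 rests, by applying Theorem 1.3 to spin modules. Their decompositions are classical; see [H] for (a) and (b), and [Mo, Ha] for (c). Let $U$ and $T$ be spaces with forms of the same kind.

**Proposition 4.1.** *(a) Let $T=T_+\oplus T_-$ with $T_\pm$ isotropic of dimension $k$. The simple Clifford module $\Lambda(U\otimes T_+)$ decomposes as $\bigoplus M\otimes M^\dagger$. Here the $M$ are pairwise non-isomorphic irreducible $\mathrm G(U)$-modules, and the $M^\dagger$ are pairwise non-isomorphic irreducible $\mathfrak a(T)$-modules. Any given irreducible $\mathrm G(U)$-module occurs when $k$ is large.*

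*(b) The same space has such a decomposition under $GL(U)\times GL(T_+)$. The $GL(U)$-modules in it are those whose Young diagrams have at most $k$ columns.*

*(c) Let the forms be symmetric and $\dim T=2k+1$. Take the spin module of $\mathfrak{so}(U\otimes T)$, meaning the sum of both half-spin modules if $\dim U$ is even. In it the multiplicity space of each irreducible $\mathfrak a(T)$-module is multiplicity-free over $\mathfrak a(U)$. Any given irreducible $\mathfrak a(U)$-module with half-integral weights occurs when $k$ is large.*

We also need to pass from $\mathrm A_Z$ to $\mathrm B(Z)$ in Proposition 3.2(b). Let $V=V_+\oplus V_-$ with $V_\pm$ isotropic of dimension $k\ge3$. Let $Z$ act as $1$ on $V_+$ and as $-1$ on $V_-$. Then $Z'=-Z$, and the centralizer of $Z$ in $\mathfrak a(V)$ is $\mathfrak l=\mathfrak{gl}(V_+)$.

**Lemma 4.2.** *Relative to $\mathfrak l$, the algebra $\mathrm B(Z)$ labels every irreducible $\mathfrak a(V)$-module. The centre of $\mathrm U(\mathfrak a(V))$ is contained in $\mathrm B(Z)\cdot\mathrm U(\mathfrak l)^{\mathfrak l}$.*

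*Proof.* Choose a Cartan subalgebra $\mathfrak h$ containing $Z$, and let $\mu\in\mathfrak h$ be invertible on $V$. By (1.2), $\operatorname{gr}\mathrm B(\mu)$ contains the coefficients of $\det(1-v\mu+F/u)$. In the orthogonal case it also contains those of
$$
\operatorname{Pf}(\mu+sF)=\operatorname{Pf}(\mu)\,\bigl(\det(\mu+sF)/\det\mu\bigr)^{1/2},
$$
as we see by expanding in powers of $s$. Thus $\operatorname{gr}\mathrm B(\mu)\supset\mathrm J_\mu$. This applies in particular to $\mu=Z$.

By Proposition 3.2(a), $\mathrm B(\mu)=\mathrm A_\mu$ for a Zariski dense set of $\mu$. The $b_{md}$ are polynomial in $\mu$, and the filtration terms of $\mathrm A_\mu$ form vector bundles over the regular locus of $\mathfrak h$. So $\mathrm B(\mu)\subset\mathrm A_\mu$ for all regular $\mu$.

Fix a real regular $\mu$. Passing to the limit gives $\mathrm B(Z)\subset\mathrm A_{Z,\mu}$. By the description of the graded algebra in Proposition 3.2(b), $\mathrm A_{Z,\mu}$ is generated by $\mathrm B(Z)$ and $\mathrm A_\mu(\mathfrak l)$. Hence
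$$
\mathrm B(Z)\subset\mathrm A_{Z,\mu}\subset\mathrm B(Z)\cdot\mathrm U(\mathfrak l).
\tag{4.1}
$$

The first inclusion shows that $\mathrm B(Z)$ is diagonalizable. By the second, $\mathrm A_{Z,\mu}$ acts on each joint eigenspace of $\mathrm B(Z)$ through $\mathrm U(\mathfrak l)$. Its spectrum is simple, so that eigenspace is multiplicity-free over $\mathfrak l$. Finally, the centre lies in $\mathrm A_{Z,\mu}$. Projecting the second inclusion onto the $\mathfrak l$-invariants gives the last statement. $\square$

*Proof of Theorem 3.3(i).* For $c\in\mathbb C$ consider the automorphism $x(t)\mapsto x(t)+c\operatorname{tr}x(1)$ of $\mathrm U(\mathfrak c)$. It commutes with $\mathrm G(W)$. It changes $\Omega$ by an invariant of degree at most one, which is central. So it preserves $\mathrm C$. We may therefore twist the given module $L$ by a character, and assume that its highest weight is integral.

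Take $V$ and $Z$ as in Lemma 4.2, with $k$ large and even. Put $\Sigma=\Lambda(V_+\otimes W)$. The operator $\beta_Z(x(t))$ on $\Sigma$ is the natural action of $x(1)\in\mathfrak{gl}(W)$ minus the scalar $\frac k2\operatorname{tr}x(1)$.

For an $\mathfrak l$-module, let the subscript $\nu$ denote its space of highest weight vectors of weight $\nu$. By Proposition 4.1(b) we have $\Sigma_\nu\cong L$ for some $\nu$, with the shifted action just described. By Theorem 1.3(i), the algebras $\mathrm D(W)$ and $\mathrm B(Z)$ have the same image in $\operatorname{End}\Sigma_\nu$.

By Proposition 4.1(a),
$$
\Sigma_\nu=\bigoplus_M M\otimes(M^\dagger)_\nu ,
$$
and $\mathrm B(Z)$ acts on the second factors. By Lemma 4.2 its spectrum on each $(M^\dagger)_\nu$ is simple. Since $\mathrm U(\mathfrak l)^{\mathfrak l}$ acts on $\Sigma_\nu$ by scalars, the same lemma shows that an eigenvalue determines the central character of $M^\dagger$. Hence it determines $M$.

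So each joint eigenspace in $L$ is a single irreducible $\mathrm G(W)$-module. Such a module is multiplicity-free over $\mathfrak a(W)$, because $\mathrm G(W)$ has at most two components. $\square$

*Proof of Theorem 3.3(ii).* Now $Z'=Z$. Put $K=\mathrm G(V_1)\times\ldots\times\mathrm G(V_r)$, and let $\mathfrak k$ be its Lie algebra. Every irreducible $K$-module is multiplicity-free over $\mathfrak k$, since this holds for each factor.

Take $W=W_+\oplus W_-$ with $W_\pm$ isotropic of large dimension $k$. By Proposition 4.1(a),
$$
\Sigma=\Lambda(V\otimes W_+)=\bigotimes_s\Lambda(V_s\otimes W_+)
=\bigoplus\,(M_1\otimes\ldots\otimes M_r)\otimes(M_1^\dagger\otimes\ldots\otimes M_r^\dagger).
$$
Through $\beta_Z$, the algebra $\mathfrak a(W)[t]$ acts on $M_s^\dagger$ by evaluation at $z_s$.

Let $\Sigma^+$ be the space of highest weight vectors for $\mathfrak a(W)$. By Proposition 3.1, $\mathrm A$ is diagonalizable on $\Sigma^+$. Each eigenvalue $\chi$ determines all the $M_s^\dagger$, and then a single line in their tensor product. Thus each joint eigenspace $\Sigma^+_\chi$ is an irreducible $K$-module, and it lies in one weight space for $\mathfrak a(W)$.

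Now apply Proposition 4.1(a) to the whole of $V$. It shows that the weight spaces of $\Sigma^+$ are irreducible $\mathrm G(V)$-modules. One of them, say $\widetilde L$, contains the given module $L$. In the symplectic case $\mathrm B(Z)$ and $\mathrm A$ have the same image by Theorem 1.3(ii), and the proof is finished.

In the orthogonal case let $\tau\in\mathrm G(W)$ be a reflection inducing the diagram automorphism of $\mathfrak a(W)$. Since $\mathrm{Cl}=\operatorname{End}\Sigma$, the automorphism of $\mathrm{Cl}$ defined by $1\otimes\tau$ is conjugation by some operator $\tilde\tau$. This operator commutes with $\mathfrak a(V)$ and permutes the weight spaces of $\Sigma^+$. It exchanges $\Sigma^+_\chi$ and $\Sigma^+_{\tau\chi}$.

By Theorem 1.3(iii), $\mathrm B(Z)$ is diagonalizable on $L$. Each of its joint eigenspaces $E\subset L$ lies in $\Sigma^+_\chi+\Sigma^+_{\tau\chi}$ for some $\chi$. If $\tau\chi=\chi$, then $E\subset\Sigma^+_\chi$. If $\tilde\tau\widetilde L\ne\widetilde L$, then only one of the two summands lies in $\widetilde L$, and it contains $E$.

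In the remaining case $\tau\chi\ne\chi$ and $\tilde\tau\widetilde L=\widetilde L$. The module $\widetilde L$ is multiplicity-free over $\mathfrak a(V)$, so $\tilde\tau$ acts on $L$ by a non-zero scalar. As $\tilde\tau$ exchanges the two summands, we get $E\cap\Sigma^+_{\tau\chi}=0$. Then projection embeds $E$ in $\Sigma^+_\chi$ as a $\mathfrak k$-module. In all three cases $E$ is multiplicity-free over $\mathfrak k$.

Finally, let $r=2$ and let $L$ have half-integral weights. Take $W$ of large odd dimension. By Proposition 4.1(c), $L$ lies in the space of $\mathfrak a(W)$-highest weight vectors of an irreducible spin or half-spin module $\Sigma$ of $\mathfrak{so}(V\otimes W)$. Let $\Sigma_s$ be the spin module of $\mathfrak{so}(V_s\otimes W)$, as in that proposition. Over the sum of these two Lie algebras, $\Sigma$ embeds in $\Sigma_1\otimes\Sigma_2$.

By Proposition 3.1, $\mathrm A$ is diagonalizable on the highest weight vectors of $\Sigma_1\otimes\Sigma_2$. Each joint eigenspace is the tensor product of one multiplicity space in $\Sigma_1$ and one in $\Sigma_2$. By Proposition 4.1(c) it is multiplicity-free over $\mathfrak k$. It remains to apply Theorem 1.3(ii). $\square$

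Labels can be combined along a chain of subalgebras. This takes us beyond symmetric pairs.

**Theorem 4.3.** *Let $G$ be $GL_N$, $SO_N$ or $Sp_N$, and let $\Gamma\subset G$ be any reductive subgroup, possibly finite. Put $\mathfrak k=\mathfrak g^\Gamma$. There is a finitely generated commutative subalgebra of $\mathrm U(\mathfrak g)^{\mathfrak k}$ that labels all irreducible rational $G$-modules.*

*Proof.* Let $\mathfrak g\supset\mathfrak m\supset\mathfrak k$. Suppose that $\mathrm D_1$ labels $L$ relative to $\mathfrak m$, and that $\mathrm D_2$ labels the irreducible $\mathfrak m$-submodules of $L$ relative to $\mathfrak k$. Then $\mathrm D_1\cdot\mathrm U(\mathfrak m)^{\mathfrak m}\cdot\mathrm D_2$ is commutative, and it labels $L$ relative to $\mathfrak k$. So it suffices to join $\mathfrak g$ to $\mathfrak k$ by steps covered by Propositions 3.1 and 3.2 and Theorem 3.3. The first two extend to reductive Lie algebras by treating each simple factor separately.

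Decompose the defining module of $G$ into isotypic components $M\otimes P$, where $P$ is an irreducible $\Gamma$-module of dimension $d$. For $GL_N$, pass to the Levi subalgebra with summands $\mathfrak{gl}(M)^{\oplus d}$, and then to their diagonals.

For the other two groups, first split the defining module into orthogonal blocks, each consisting of one self-dual component or two mutually dual ones. If $P$ is orthogonal, continue inside the block through
$$
\mathfrak a(M)^{\oplus d}\supset\mathfrak a(M).
$$
If $P$ is not self-dual, continue through
$$
\mathfrak{gl}(M)^{\oplus d}\supset\mathfrak{gl}(M).
$$
If $P$ is symplectic, continue through
$$
\mathfrak{gl}(M)^{\oplus d/2}\supset\mathfrak{gl}(M)\supset\mathfrak a(M).
$$
Only rational modules of connected classical groups occur along these chains, so every step is covered. $\square$

## References

[BM] V. Bargmann and M. Moshinsky, *Group theory of harmonic oscillators II*, Nuclear Phys. **23** (1961), 177–199.

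[FF] B. Feigin and E. Frenkel, *Affine Kac–Moody algebras at the critical level and Gelfand–Dikii algebras*, Int. J. Mod. Phys. **A7**, Suppl. 1A (1992), 197–215.

[FFRe] B. Feigin, E. Frenkel and N. Reshetikhin, *Gaudin model, Bethe ansatz and critical level*, Commun. Math. Phys. **166** (1994), 27–62.

[FFRy] B. Feigin, E. Frenkel and L. Rybnikov, *Opers with irregular singularity and spectra of the shift of argument subalgebra*, Duke Math. J. **155** (2010), 337–363.

[FFT] B. Feigin, E. Frenkel and V. Toledano Laredo, *Gaudin models with irregular singularities*, Adv. Math. **223** (2010), 873–948.

[H] R. Howe, *Perspectives on invariant theory: Schur duality, multiplicity-free actions and beyond*, Israel Math. Conf. Proc. **8** (1995), 1–182.

[Ha] K. Hasegawa, *Spin module versions of Weyl's reciprocity theorem for classical Kac–Moody Lie algebras*, Publ. RIMS **25** (1989), 741–828.

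[HKRW] I. Halacheva, J. Kamnitzer, L. Rybnikov and A. Weekes, *Crystals and monodromy of Bethe vectors*, Duke Math. J. **169** (2020), 2337–2419.

[IR] A. Ilin and L. Rybnikov, *On classical limits of Bethe subalgebras in Yangians*, Transform. Groups **26** (2021), 537–564.

[JMPW] B. R. Judd, W. Miller, J. Patera and P. Winternitz, *Complete sets of commuting operators and O(3) scalars in the enveloping algebra of SU(3)*, J. Math. Phys. **15** (1974), 1787–1799.

[K] B. Kostant, *Lie group representations on polynomial rings*, Amer. J. Math. **85** (1963), 327–404.

[M] S. V. Manakov, *Note on the integration of Euler's equations of the dynamics of an n-dimensional rigid body*, Funct. Anal. Appl. **10** (1976), 328–329.

[MN] M. Moshinsky and J. G. Nagel, *Complete classification of states of supermultiplet theory*, Phys. Lett. **5** (1963), 173–174.

[Mo] A. O. Morris, *Spin representation of a direct sum and a direct product*, J. London Math. Soc. **33** (1958), 326–333.

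[MTV] E. Mukhin, V. Tarasov and A. Varchenko, *A generalization of the Capelli identity*, Progr. Math. **270** (2009), 383–398.

[NO] M. Nazarov and G. Olshanski, *Bethe subalgebras in twisted Yangians*, Commun. Math. Phys. **178** (1996), 483–506.

[PY] D. Panyushev and O. Yakimova, *Poisson-commutative subalgebras of $S(\mathfrak g)$ associated with involutions*, Int. Math. Res. Not. (2021), 18367–18406.

[Ra] G. Racah, *Group theory and spectroscopy*, Ergeb. Exakt. Naturwiss. **37** (1965), 28–84.

[R1] L. Rybnikov, *Centralizers of certain quadratic elements in Poisson–Lie algebras and the method of translation of invariants*, Russian Math. Surveys **60** (2005), 367–369.

[R2] L. Rybnikov, *The argument shift method and the Gaudin model*, Funct. Anal. Appl. **40** (2006), 188–199.

[R3] L. Rybnikov, *Uniqueness of higher Gaudin Hamiltonians*, Rep. Math. Phys. **61** (2008), 247–252.

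[R4] L. Rybnikov, *A proof of the Gaudin Bethe ansatz conjecture*, Int. Math. Res. Not. (2020), 8766–8785.

[S] E. K. Sklyanin, *Boundary conditions for integrable quantum systems*, J. Phys. **A21** (1988), 2375–2389.

[Sh] V. V. Shuvalov, *On limits of Mishchenko–Fomenko subalgebras in Poisson algebras of semisimple Lie algebras*, Funct. Anal. Appl. **36** (2002), 298–305.

[VY1] B. Vicedo and C. Young, *Cyclotomic Gaudin models: construction and Bethe ansatz*, Commun. Math. Phys. **343** (2016), 971–1024.

[VY2] B. Vicedo and C. Young, *$(\mathfrak{gl}_M,\mathfrak{gl}_N)$-dualities in Gaudin models with irregular singularities*, SIGMA **14** (2018), 040.
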